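\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{mathrsfs}

\newcommand{\pv}[1]{\mathbf{#1}}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\til}{\widetilde}
\newcommand{\Gc}{\mathscr G}
\newcommand{\Hc}{\mathscr H}
\newcommand{\Ec}{\mathscr E}
\newcommand{\esc}{\lozenge}
\newcommand{\red}{\rightsquigarrow}
\newcommand{\malce}{\mathbin{\text{\textcircled{\scriptsize m}}}}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tab}{tab}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem*{Thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\numberwithin{equation}{section}

\title[Complexity is not computable]{Group Complexity of Finite Semigroups and Automata is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}

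\begin{document}

\begin{abstract}
Krohn and Rhodes asked in 1968 whether the group complexity of a finite
semigroup can be computed. Henckell, Rhodes and Steinberg gave an effective
lower bound and suggested that it might be tight. We prove that no effective
lower bound is tight. For each $n\geq 2$, we construct from a Turing machine a
finite monoid whose complexity is $1$ if the machine halts and $n$ if it does
not. This contradicts the decidability theorems announced by Margolis, Rhodes
and Schilling.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the Prime Decomposition Theorem of Krohn and Rhodes~\cite{PDT}, each finite
semigroup $S$ admits a division
\begin{equation}\label{complexity}
S\prec A_n\wr G_n\wr A_{n-1}\wr\cdots\wr G_1\wr A_0
\end{equation}
with finite groups $G_i$ and finite aperiodic semigroups $A_i$. The least such
$n$ is the \emph{complexity} $c(S)$. The problem of computing it goes back
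to~\cite{KRannals}. Since the divisions \eqref{complexity} can be enumerated,
the whole difficulty lies in certifying lower bounds.

Complexity is computable for completely regular semigroups~\cite{KRannals} and
for semigroups with at most two non-zero $\mathscr J$-classes~\cite{2J}.
Membership is decidable in the two halves $\pv A\ast\pv G$ and
$\pv G\ast\pv A$ of complexity one~\cite{RT,half}. Rhodes and Tilson~\cite{RT}
introduced the Type I--Type II lower bound. Henckell, Rhodes and
Steinberg~\cite{HRS} recast the Presentation Lemma~\cite{pl} in terms of flows
and obtained a stronger effective lower bound, leaving its tightness open.

More recently, Margolis, Rhodes and Schilling announced that the bound
of~\cite{HRS} is tight for complexity one~\cite{MRS1}, and that a modification
of it is tight at all levels~\cite{MRS2}, so that complexity would be
computable; see also their survey~\cite{MRS3}. The purpose of this paper is to
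prove the opposite.

\begin{Thm*}
Let $n\geq 2$. There is an algorithm that constructs from a Turing machine $U$
a finite monoid $M$ such that $c(M)=1$ if $U$ halts on the empty input, and
$c(M)=n$ otherwise.
\end{Thm*}

Consequently every computable lower bound, that of~\cite{HRS} included, is at
most $1$ on monoids of arbitrarily large complexity. Membership is undecidable
in every positive level of the complexity hierarchy, and
$\pv G\ast\pv A$-pointlike pairs are undecidable. The theorem is incompatible
with the main statements of the preprints~\cite{MRS1,MRS2}. We have not traced
the conflict to a particular step of their arguments. In view of it, we give a
proof that uses very little semigroup theory: beyond basic facts on semidirect
products, it needs only the Prime Decomposition Theorem and the complexity of
triangular matrix monoids~\cite{Kambites}, and for $n=2$ it needs neither.

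The idea is as follows. An aperiodic automaton cannot count modulo $2$.
However, if it may guess each letter in advance, then it can keep the count up
to its first correct guess, however large the alphabet. This allows a single
aperiodic strategy in a game to do the work of a finite team of strategies. A
team can check a large set of constraints, each member looking after one of
them. So a game can be simulated by an exponentially smaller game, and a
self-referential construction then encodes the halting problem.

Several ingredients come from elsewhere. The passage from compression to
undecidability is the method of Durand, Romashchenko and Shen~\cite{DRS} and of
Ji, Natarajan, Vidick, Wright and Yuen~\cite{MIP}; see~\cite{Marks} for an
abstract account. Checking a computation by a game is due to Chandra, Kozen and
Stockmeyer~\cite{CKS}. Finite teams of tokens moving in a non-deterministic
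automaton are studied in~\cite{population,explorable}. Set-partition flows are
from~\cite{HRS}. Our use of involutions is modelled on the operator
$(\ )^{\omega+\ast}$ and the Tall Fork example of that paper; a related device
appears in~\cite{smallish}. The proof of Lemma~\ref{folding} is the classical
argument behind~\cite{RT} and the Presentation Lemma.

We first set up flows for finite games. Next we prove the Compression Lemma and
deduce that the existence of aperiodic flows is undecidable, even for
constraints given by Horn clauses. We then translate Horn clauses into
set-partition flows and compute the complexity of the resulting monoids. A
small example closes the paper. For undefined terms
see~\cite{qtheor,Eilenberg}.

\section{Flows and Games}

\subsection{Automata and cascades}
We write $\pv A$ and $\pv G$ for the pseudovarieties of aperiodic monoids and
of groups. The monoids of complexity at most $k$ form the pseudovariety
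$\pv C_k$, where $\pv C_0=\pv A$ and $\pv C_{k+1}=\pv A\ast\pv G\ast\pv C_k$.
An element $s$ of a monoid is \emph{aperiodic} if $s^m=s^{m+1}$ for some $m$.

An \emph{automaton} over a finite alphabet $X$ is a finite non-empty set $Q$
with a right action of $X^*$ by total functions. There is no initial state. Its
transition monoid is denoted $M(Q)$, and $Q$ is \emph{aperiodic} if
$M(Q)\in\pv A$.

Given a finite non-empty set $P$ and maps $t_{q,x}\colon P\to P$, we can
\emph{adjoin a coordinate} to $Q$ by forming the cascade
$(p,q)x=(pt_{q,x},qx)$. Note that the new coordinate is updated according to
the letter and the \emph{old} values of the earlier coordinates. If the
$t_{q,x}$ generate a monoid in $\pv W$ and $M(Q)\in\pv W'$, then the transition
monoid of the cascade is in $\pv W\ast\pv W'$. We call the new coordinate a
\emph{register} if each $t_{q,x}$ is the identity or a constant. Since
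$\pv A\ast\pv A=\pv A$, adjoining a register preserves aperiodicity. In
describing a coordinate, we list only the cases in which it may change.

For $d,t\in\{0,1\}^m$, let $d\triangleright t$ be obtained from $d$ by changing
the first bit in which it differs from $t$, and put $t\triangleright t=t$. This
is one step of bit-fixing routing on the hypercube~\cite{VB}. The
\emph{parity} of $d$ is the sum of its bits modulo $2$.

\begin{Lemma}[Hypercube lemma]\label{cube}
If $d\neq t$, then $d$ and $d\triangleright t$ have opposite parities.
Aperiodicity is preserved by adjoining a coordinate $d\in\{0,1\}^m$ each of
whose updates is the identity, a constant or a map
$d\mapsto d\triangleright t$.
\end{Lemma}
\begin{proof}
The first statement is clear. The map $d\mapsto d\triangleright t$ sets $d_i$
to $t_i$ if $d_j=t_j$ for all $j<i$, and otherwise leaves $d_i$ alone. So
$d_1,\ldots,d_m$ can be adjoined one after another as registers.
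\end{proof}

\emph{From now on we fix $n\geq 2$ and put $\pv V=\pv C_{n-2}$.} Let $\Theta_r$
be the monoid of all maps $\theta$ of $\{0,1\}^r$ to itself such that the
$i$th bit of $\delta\theta$ depends only on $\delta_1,\ldots,\delta_i$. It is
the $r$-fold wreath product of the full transformation monoid on two points.

\begin{Lemma}\label{counter}
There exists $r\geq 1$ with $\Theta_r\notin\pv V$.
\end{Lemma}
\begin{proof}
For $n=2$ take $r=1$. In general, the monoid of all $n\times n$ upper
triangular matrices over $\mathbb F_2$ has complexity $n-1$~\cite{Kambites}.
Its subgroups are $2$-groups. Indeed, a group element of odd order $k$ is
annihilated by the separable polynomial $t^{k+1}-t$ and has eigenvalues in
$\{0,1\}$, so it is idempotent. By the Prime Decomposition Theorem, the monoid
divides a wreath product of flip-flops and groups of order $2$, each acting on
two points. Hence it divides some $\Theta_r$.
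\end{proof}

We fix such an $r$ and write $\Theta=\Theta_r$. In all estimates of running
time, $r$ is a constant.

\subsection{Games}
We use the flows of~\cite[Section 2]{HRS}, but without a lattice structure.

\begin{Def}[Game, flow]
A \emph{game} $\Gc$ consists of a finite non-empty alphabet $X$, a finite
non-empty set $L$ of \emph{positions} and a set of \emph{moves}
$\ell\xrightarrow{x}\ell'$, with $\ell,\ell'\in L$ and $x\in X$. A \emph{flow}
for $\Gc$ on an automaton $Q$ over $X$ is a map $F\colon Q\to L$ such that
$qF\xrightarrow{x}qxF$ is a move for all $q\in Q$ and $x\in X$. It is an
\emph{aperiodic flow} if $M(Q)\in\pv A$, and a \emph{$\pv V$-flow} if
$M(Q)\in\pv V$.
\end{Def}

Thus a flow is a finite-state strategy for answering each letter with a move.
Let $\|\Gc\|$ be the least value of $|M(Q)|$ over all $\pv V$-flows for $\Gc$,
with $\|\Gc\|=\infty$ if there are none. We write $\Gc\red\Gc'$ if the following
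two conditions hold:
\begin{enumerate}
\item if $\Gc$ has an aperiodic flow, then so does $\Gc'$;
\item $\|\Gc\|\leq\|\Gc'\|$.
\end{enumerate}
This relation is transitive.

\begin{Lemma}\label{inflate}
Suppose that the letters and positions of $\Gc'$ are mapped onto those of
$\Gc$, and that the moves of $\Gc'$ are exactly the triples mapping to moves of
$\Gc$. Then $\Gc\red\Gc'$.
\end{Lemma}
\begin{proof}
Given a flow for $\Gc$, let each letter of $\Gc'$ act as its image does, and
lift the positions arbitrarily. Given a flow for $\Gc'$, let each letter of
$\Gc$ act as a chosen preimage does, and project the positions. In both cases
the new transition monoid is contained in the old one.
\end{proof}

\subsection{Clause systems}
\begin{Def}[Clause system]
A \emph{clause system} $\Sigma=(X,V,C)$ consists of a finite non-empty alphabet
$X$, a finite set $V$ of Boolean variables and a finite non-empty set $C$ of
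\emph{clauses}. A clause $c$ is a letter $x_c\in X$ together with a disjunction
of literals in the symbols $v,v'$, for $v\in V$. We regard $\Sigma$ as the game
with positions $\{0,1\}^V$ in which $\ell\xrightarrow{x}\ell'$ is a move if all
clauses with letter $x$ hold when $v$ is evaluated in $\ell$ and $v'$ in
$\ell'$. The system is \emph{narrow} if each clause has at most three literals,
and \emph{Horn} if each clause has at most one positive literal.
\end{Def}

The next lemma is Tseitin's encoding of circuits~\cite{Tseitin}.

\begin{Lemma}\label{circuits}
Let $\Gc$ be a game with positions $\{0,1\}^m$, given by listing for each letter
a Boolean circuit that recognizes its moves. One can construct in polynomial
time a narrow system $\Sigma$ with $\Gc\red\Sigma$.
\end{Lemma}
\begin{proof}
We may assume that gates have at most two inputs. Take a variable for each of
the $m$ bits and one for each gate of each circuit. The clauses with letter $x$
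say that the unprimed gate variables of the circuit for $x$ are correctly
computed from the unprimed and primed bits, and that the output is true. Three
literals per clause suffice. A flow $F$ for $\Gc$ extends to one for $\Sigma$ on
the same automaton, by evaluating the circuit for $x$ at $(qF,qxF)$. A flow for
$\Sigma$ restricts to one for $\Gc$.
\end{proof}

\section{The Compression Lemma}

Fix a narrow system $\Sigma=(X,V,C)$. As a game it has exponentially many
positions. We shall replace it with a game $\wh\Sigma$ of polynomial size, and
also with a Horn system $\Sigma^h$.

\subsection{The guessing game}
Put $Y=X\sqcup V\sqcup\{0,1\}$ and $Z=Y\sqcup C$. Think of a letter $v\in V$ as
asking for the value of $v$, of a letter $0$ or $1$ as an assertion about the
answer, and of a letter $c\in C$ as ending a round. Let $V_c$ be the set of the
at most three variables occurring, primed or not, in $c$. Let $\ast$ be a new
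symbol and put $V_\ast=\emptyset$.

\begin{Def}[Checker]
A \emph{checker} is a tuple $(c,\alpha,\beta,\kappa,\lambda)$ with \emph{mode}
$c\in C\cup\{\ast\}$, with $\alpha\in\{0,1\}^{V_c}$ and with
$\beta,\kappa,\lambda\in\{0,1\}$. For $z\in Z$, its \emph{$z$-successors} are
the checkers $(c,\alpha',\beta',\kappa',\lambda')$ of the same mode such that:
\begin{enumerate}
\item[(C1)] if $c\in C$ and $z=x_c$, then $(\alpha,\alpha')$ satisfies $c$;
\item[(C2)] if $z\in V_c$, then $\beta'=\alpha(z)$;
\item[(C3)] $\kappa'=1$ if $z\in\{0,1\}$ and $z\neq\beta$; $\kappa'=0$ if
$z\in C$; and $\kappa'=\kappa$ otherwise;
\item[(C4)] $\lambda'=1$ if $z\in C$, $\kappa=0$ and $c\in\{z,\ast\}$; and
$\lambda'=\lambda$ otherwise.
\end{enumerate}
A checker is \emph{fresh} if $\kappa=\lambda=0$. It is \emph{successful} if
either $c\in C$ and $\lambda=1$, or $c=\ast$ and $\lambda=0$.
\end{Def}

So $\kappa$ records whether the answer $\beta$ has been contradicted in the
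current round. A checker of mode $\ast$ needs to be contradicted in every
completed round. A checker of mode $c\in C$ needs to get through some round
ending in $c$ without being contradicted.

\begin{Def}[Guessing game]
The game $\wh\Sigma$ has alphabet
\[Z\sqcup\{\#\}\sqcup\Theta\sqcup\{\iota_\delta\mid\delta\in\{0,1\}^r\}.\]
Its positions are the \emph{escape} $\esc$ and the triples $(\ell,j,\delta)$,
where $\ell$ is a checker, $1\leq j\leq r+1$ and $\delta\in\{0,1\}^r$. Its moves
are as follows, where $f$ ranges over all fresh checkers:
\begin{enumerate}
\item $(\ell,j,\delta)\xrightarrow{z}(\ell',j,\delta)$ if $z\in Z$ and $\ell'$
is a $z$-successor of $\ell$;
\item $(\ell,j,\delta)\xrightarrow{\#}(f,\min\{j+1,r+1\},\delta)$;
\item $(\ell,j,\delta)\xrightarrow{\#}\esc$ if $\ell$ is successful;
\item $(\ell,r+1,\delta)\xrightarrow{\theta}(f,1,\delta\theta)$ for
$\theta\in\Theta$;
\item $(\ell,j,\delta)\xrightarrow{\theta}\esc$ for $\theta\in\Theta$ and
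$j\leq r$;
\item $\esc\xrightarrow{y}\esc$ for $y\in Z\cup\{\#\}\cup\Theta$;
\item $s\xrightarrow{\iota_\delta}(f,1,\delta)$ for every position $s$.
\end{enumerate}
\end{Def}

There are at most $64(|C|+1)$ checkers. Hence the full list of letters,
positions and moves of $\wh\Sigma$ can be computed from $\Sigma$ in polynomial
time.

\begin{Prop}\label{forward}
If $\Sigma$ has an aperiodic flow, then so does $\wh\Sigma$.
\end{Prop}
\begin{proof}
Let $F$ be a flow for $\Sigma$ on an aperiodic automaton $Q$, and let the letters
outside $X$ act trivially on $Q$. Write $q$ for the state of $Q$. Adjoin the
following registers in order, each with values in $\{0,1\}$.
\begin{itemize}
\item A register $\beta$, which $v\in V$ sets to the value of $v$ in $qF$.
\item A register $\kappa$, which follows (C3) on $Z$ and is set to $0$ by the
letters outside $Z$.
\item For each $c\in C$ a register $\lambda_c$, which is set to $1$ by the
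letter $c$ if $\kappa=0$, and is set to $0$ by the letters outside $Z$.
\end{itemize}
Put $\lambda_\ast=\max_{c\in C}\lambda_c$. For each mode $c$, a state now
determines the checker
\[\ell_c=(c,(qF)|_{V_c},\beta,\kappa,\lambda_c).\]
Since $F$ is a flow, a letter $z\in Z$ replaces $\ell_c$ with a $z$-successor.
The other letters make it fresh. At every state some $\ell_c$ is successful,
because either $\lambda_\ast=0$ or $\lambda_c=1$ for some $c\in C$.

Choose $m\geq 1$ and a surjection
$\mu\colon\{0,1\}^m\to(C\cup\{\ast\})^r$. Adjoin further coordinates as follows.
\begin{itemize}
\item A coordinate $j\in\{1,\ldots,r+1\}$. The letter $\#$ replaces it with
$\min\{j+1,r+1\}$, and the letters $\theta,\iota_\delta$ set it to $1$. These
maps preserve the order, so they generate an aperiodic monoid.
\item Registers $c_1,\ldots,c_r\in C\cup\{\ast\}$. If $j\leq r$, the letter $\#$
sets $c_j$ to a mode $c$ for which $\ell_c$ is successful. We let
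$t\in\{0,1\}^m$ denote the lexicographically least preimage of
$(c_1,\ldots,c_r)$ under $\mu$.
\item Coordinates $d^1,\ldots,d^r\in\{0,1\}^m$, whose parities we denote by
$\delta=(\delta_1,\ldots,\delta_r)$. The letter $\iota_{\delta'}$ sets $d^i$ to a
fixed vector of parity $\delta'_i$. Given $\delta_1,\ldots,\delta_{i-1}$, an
element $\theta\in\Theta$ acts on the $i$th bit as the identity, a constant or
the transposition. Accordingly, the letter $\theta$ leaves $d^i$ alone, sets it
to a fixed vector whose parity is that constant, or replaces it with
$d^i\triangleright t$.
\end{itemize}
The \emph{current checker} $\ell$ is $\ell_c$, where $c=\mu(d^j)_j$ if
$j\leq r$, and $c=\ast$ if $j=r+1$. Finally, adjoin a register
$\varepsilon\in\{0,1\}$. It is set to $0$ by each $\iota_{\delta'}$. It is set to
$1$ by $\#$ if $\ell$ is successful, and by each $\theta\in\Theta$ if $j\leq r$.
The resulting automaton is aperiodic by Lemma~\ref{cube}.

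Consider the states satisfying
\begin{equation}\label{invariant}
\varepsilon=1\quad\text{or}\quad \mu(d^i)_i\neq c_i\ \text{for all}\ i<j.
\end{equation}
They form a subautomaton. Indeed, the letters of $Z$ change nothing in
\eqref{invariant}, and the letters $\theta,\iota_{\delta'}$ make $j=1$. If $\#$
is read with $j\leq r$ and leaves $\varepsilon=0$, then the mode $\mu(d^j)_j$ was
unsuccessful, whereas the mode stored in $c_j$ was successful.

Label a state of this subautomaton by $\esc$ if $\varepsilon=1$, and by
$(\ell,j,\delta)$ otherwise. This is a flow. The only case that is not immediate
from the construction is that of a letter $\theta$ read when $\varepsilon=0$ and
$j=r+1$. There \eqref{invariant} gives $d^i\neq t$ for all $i$, and so the new
vector of parities is $\delta\theta$ by Lemma~\ref{cube}.
\end{proof}

\subsection{The Horn form}
\begin{Def}[Horn form]
The Horn system $\Sigma^h$ has the alphabet of $\wh\Sigma$. It has a variable
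$\ov s$, read ``$s$ is excluded'', for each position $s$ of $\wh\Sigma$, and a
variable $p_\delta$ for each $\delta\in\{0,1\}^r$. Its clauses are:
\begin{enumerate}
\item[(H1)] $\bigwedge\{\ov{s_1}^{\,\prime}\mid s\xrightarrow{y}s_1\}
\Rightarrow\ov s$ with letter $y$, for each position $s$ and letter $y$;
\item[(H2)] $p_\delta\Rightarrow p'_\delta$ with each letter of $Z\cup\{\#\}$;
$p_\delta\Rightarrow p'_{\delta\theta}$ with letter $\theta\in\Theta$; and
$p'_\delta$ with letter $\iota_\delta$;
\item[(H3)] $p_\delta\wedge p_{\gamma}\Rightarrow\ov s$ for
$\delta\neq\gamma$ and $s\neq\esc$;
\item[(H4)] $\bigvee_s\neg\ov s$.
\end{enumerate}
The letters of (H3) and (H4) are immaterial and are chosen arbitrarily.
\end{Def}

\begin{Prop}\label{tohorn}
If an automaton carries a flow for $\wh\Sigma$, then it carries one for
$\Sigma^h$.
\end{Prop}
\begin{proof}
Let $F$ be a flow for $\wh\Sigma$. Make $\ov s$ true at $q$ if and only if
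$qF\neq s$. Make $p_\delta$ true at $q$ if and only if $qF$ is $\esc$ or has last
entry $\delta$. Then (H1) holds because $F$ is a flow, and (H2) follows from the
list of moves. Two of the $p_\delta$ are true only where $qF=\esc$, which gives
(H3). Clause (H4) is clear.
\end{proof}

The following proposition is the heart of the matter.

\begin{Prop}\label{backward}
Suppose that $\Sigma^h$ has a flow on $Q$, where $M(Q)\in\pv V$. Then $\Sigma$
has a flow on an automaton whose transition monoid is isomorphic to a proper
submonoid of $M(Q)$.
\end{Prop}
\begin{proof}
For $w,w'\in Z^*$, write $w\equiv w'$ if they act in the same way on $Q$. Let
$P$ be the set of pairs $(q,s)$ such that $\ov s$ is false at $q$. It is
non-empty by (H4). By (H1), for each $(q,s)\in P$ and each letter $y$ we can
choose a move $s\xrightarrow{y}s_1$ with $(qy,s_1)\in P$. Setting
$(q,s)y=(qy,s_1)$ makes $P$ an automaton. We assume nothing about $M(P)$.

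Call $a=(q,s)\in P$ a \emph{token} if $s\neq\esc$. We apply the words mode, fresh
and successful to $a$ through its checker, whose entries we write as
$\alpha(a),\beta(a),\kappa(a),\lambda(a)$. Words over $Z$ take tokens to tokens
of the same mode.

\smallskip
\emph{Step 1. For each $w\in Z^*$ there is a fresh token $a$ such that $aw'$ is
successful for all $w'\equiv w$.}

Suppose that this fails for $w$. Let $Q'$ be the set of states $q$ for which
there is a fresh token $(q,(\ell,1,\delta))$ with $p_\delta$ true at $q$. By
(H3), $q$ determines $\delta$. The resulting map $Q'\to\{0,1\}^r$ is onto, as
one sees by applying $\iota_\delta$ to any element of $P$.

Let $a$ be such a token over $q\in Q'$, and let $\theta\in\Theta$. By assumption
there is $w_1\equiv w$ with $aw_1$ unsuccessful, and so $aw_1\#$ is again a fresh
token. Continuing in this way, we find $w_1,\ldots,w_r\equiv w$ such that
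$aw_1\#\cdots w_r\#\theta$ has a position $(f,1,\delta\theta)$ with $f$ fresh.
This token lies over $q(w\#)^r\theta$, where $p_{\delta\theta}$ is true by (H2).
Thus $(w\#)^r\theta$ maps $Q'$ into itself and induces $\theta$ on $\{0,1\}^r$.
So $\Theta$ divides $M(Q)$, contrary to $\Theta\notin\pv V$.

\smallskip
For a fresh token $a$, put
\[K(a)=\{u\in Y^*\mid\kappa(au)=0\}.\]
By (C3), this set contains the empty word and is closed under taking prefixes
and under appending letters of $X\cup V$. Moreover, for $u\in K(a)$ and
$i\in\{0,1\}$, we have $ui\in K(a)$ if and only if $\beta(au)=i$. For $c\in C$,
let $K_c$ be the union of the sets $K(b)$ over all fresh tokens $b$ of mode $c$.
Put
\[W=\{u\in Y^*\mid u'\in K_c\ \text{for all}\ c\in C\ \text{and all}\
u'\in Y^*\ \text{with}\ u'\equiv u\}.\]

\smallskip
\emph{Step 2. There is a fresh token $a$ of mode $\ast$ with
$K(a)\subseteq W$.}

Suppose not. We build a word $w=u_1c_1\cdots u_kc_k$, with $u_i\in Y^*$ and
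$c_i\in C$, together with words $u_i'\in Y^*\setminus K_{c_i}$ such that
$u'_i\equiv u_i$. Start with the empty word and treat the finitely many fresh
tokens $a$ of mode $\ast$ in turn. If the word $w$ built so far has
$\lambda(aw)=1$, do nothing. Otherwise $aw$ is fresh, so there is
$u\in K(aw)\setminus W$. Choose $c\in C$ and $u'\in Y^*\setminus K_c$ with
$u'\equiv u$, and append $uc$ to $w$. By (C4) this makes $\lambda(aw)=1$, and
later letters do not change that. At the end, $aw$ is unsuccessful for every
fresh token $a$ of mode $\ast$.

Now put $w'=u'_1c_1\cdots u'_kc_k$, so that $w'\equiv w$. If $b$ is a fresh
token of mode $c\in C$, then $bu'_ic_i$ is again fresh. This is clear from (C3)
and (C4) if $c\neq c_i$, while for $c=c_i$ we have $\kappa(bu_i')=1$ because
$u_i'\notin K_c$. Hence $bw'$ is fresh, and so unsuccessful. No fresh token
therefore succeeds on both $w$ and $w'$, contradicting Step 1.

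\smallskip
\emph{Step 3. Construction of the flow.}

Fix $a$ as in Step 2. For $u\in K(a)$, let $J(u)$ be the set of fresh tokens $b$
with mode in $C$ such that $u\in K(b)$. As $u\in W$, the set $J(u)$ contains a
token of each mode $c\in C$. Fix $u\in K(a)$ with $J(u)$ minimal under
inclusion. Since the sets $K(b)$ are closed under prefixes,
\begin{equation}\label{stable}
J(uw)=J(u)\quad\text{whenever}\quad uw\in K(a).
\end{equation}

For $w\in X^*$ and $v\in V$, define $v[w]=\beta(auwv)$. Put $i=v[w]$. Then
$uwvi\in K(a)$, and so \eqref{stable} yields
\begin{equation}\label{agree}
\beta(buwv)=v[w]\quad\text{for all}\ b\in J(u).
\end{equation}
Let $i'$ be the other bit, and let $b$ be a fresh token with mode in $C$. Then
$uwvi'\notin K(b)$. This follows from \eqref{agree} if $b\in J(u)$, and from
closure under prefixes if $b\notin J(u)$. As $C\neq\emptyset$, we get
$uwvi'\notin W$, whereas $uwvi\in K(a)\subseteq W$. Thus
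\[v[w]=1\iff uwv1\in W.\]
Membership of a word over $Y$ in $W$ depends only on its $\equiv$-class. Hence
$v[w]$ depends only on the image of $w$ in the submonoid $N$ of $M(Q)$ generated
by $X$.

Regard $N$ as an automaton over $X$ by right multiplication; its transition
monoid is isomorphic to $N$. Label the image of $w$ by $(v[w])_{v\in V}$. To
check a clause $c$, take $b\in J(u)$ of mode $c$. By (C2) and \eqref{agree}, for
every $w\in X^*$ the assignment $\alpha(buw)$ is $(v[w])_{v\in V_c}$. By (C1),
the pair $(\alpha(buw),\alpha(buwx_c))$ satisfies $c$. So we have a flow for
$\Sigma$.

\smallskip
\emph{Step 4. The submonoid $N$ is proper.}

Take $\delta\neq\gamma$ in $\{0,1\}^r$ and a token $(q,s)\in P\iota_\delta$. For
$w\in X^*$, the variable $p_\delta$ is true at $qw$ by (H2), and there is a token
over $qw$. So $p_\gamma$ is false at $qw$ by (H3). As it is true at
$q\iota_\gamma$, the image of $\iota_\gamma$ is not in $N$.
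\end{proof}

Propositions~\ref{forward}, \ref{tohorn} and~\ref{backward} together give the
result we were after.

\begin{Lemma}[Compression Lemma]\label{compression}
Let $\Sigma$ be a narrow system.
\begin{enumerate}
\item If $\Sigma$ has an aperiodic flow, then so do $\wh\Sigma$ and $\Sigma^h$.
\item If $\Sigma^h$ has a $\pv V$-flow, then so does $\Sigma$.
\item If $\wh\Sigma$ has a $\pv V$-flow, then $\|\Sigma\|<\|\wh\Sigma\|$.
\end{enumerate}
\end{Lemma}

\section{The Halting Problem: Flow Form}

\subsection{Games defined by machines}
Our Turing machines are deterministic and have a single tape, with cells indexed
by $\mathbb Z$. The head starts at cell $0$, and a halted configuration repeats
forever. For a machine $T$, a binary word $w$ and $k\geq 1$, let $\Gc(T,w,k)$ be
the game whose letters and positions are the elements of $\{0,1\}^k$, and in
which $\ell\xrightarrow{x}\ell'$ is a move if $T$ accepts $w\ell x\ell'$ within
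$2^k$ steps.

\begin{Prop}\label{succinct}
From $(T,w,1^k)$ one can construct in polynomial time a narrow system
$\Sigma(T,w,k)$ with $\Gc(T,w,k)\red\Sigma(T,w,k)$.
\end{Prop}
\begin{proof}
For $y\in\{0,1\}^{3k}$, let $\tab_y(t,j)$ be the content of cell $j$ at time $t$
in the computation on $wy$, together with the state of $T$ if the head is there.
There is a local rule $f$, read off from $T$, such that
\[\tab_y(t+1,j)=f\bigl(\tab_y(t,j-1),\tab_y(t,j),\tab_y(t,j+1)\bigr).\]
A \emph{claim} is a tuple $(y,t,j,s)$, where $0\leq t\leq 2^k$,
$|j|+t\leq 2^{k+1}$ and $s=(s_{-1},s_0,s_1)$ is a triple of possible cell
contents. It is \emph{true} if $s_i=\tab_y(t,j+i)$ for $i=-1,0,1$.

Define a game $\Gc'$ with six letters $0,1,g,e_{-1},e_0,e_1$. A position consists
of two words $\ell,x\in\{0,1\}^k$ and a claim $(y,t,j,s)$. The moves are as
follows; what is not mentioned is unchanged.
\begin{itemize}
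\item A letter $0$ or $1$ is appended to $x$, and the first bit of $x$ is
deleted.
\item On $g$, the word $\ell$ is replaced with any $\ell'$, and the claim with
any claim $(\ell x\ell',2^k,j',s')$ in which $s'_0$ contains the accepting state.
\item On $e_i$ with $t>0$, the claim is replaced with any claim $(y,t-1,j+i,s')$
such that $f(s')=s_i$.
\item On $e_i$ with $t=0$, there is a move if and only if
$s_i=\tab_y(0,j+i)$, and it changes nothing.
\end{itemize}
Write $t$ and $j$ in binary. Then positions are encoded by bit strings of
polynomial length, and circuits recognizing the moves can be constructed in
polynomial time. Strings encoding no position take part in no move. By
Lemma~\ref{circuits}, it suffices to prove $\Gc(T,w,k)\red\Gc'$.

Let $F$ be a flow for $\Gc(T,w,k)$ on an aperiodic automaton $Q$. Start with the
automaton consisting of the word $x$ alone. It is aperiodic, since it only
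stores the last $k$ bits read. Adjoin a coordinate $q\in Q$, which $g$ replaces
with $qx$. Then adjoin a coordinate ranging over the true claims. The letter $g$
sets it to a true claim, of the form required above, witnessing the move
$qF\xrightarrow{x}qxF$. If $t>0$, the letter $e_i$ replaces it with the true
claim beginning $(y,t-1,j+i)$. These maps generate an aperiodic monoid: a
product involving a constant is constant, and a non-empty product of the $e_i$
lowers $t$ if $t>0$ and fixes the claims with $t=0$. The cascade is therefore
aperiodic, and taking $\ell=qF$ gives a flow for $\Gc'$.

Conversely, consider a flow for $\Gc'$ on an automaton $Q$. Every state has a
transition on each $e_i$, so induction on $t$ shows that all claims occurring in
the flow are true. Let the letter $x=x_1\cdots x_k\in\{0,1\}^k$ act on $Q$ as the
word $x_1\cdots x_kg$, and label each state by its word $\ell$. If $x$ leads from
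a state labelled $\ell$ to one labelled $\ell'$, then the claim at the latter
shows that $T$ accepts $w\ell x\ell'$ within $2^k$ steps. So this is a flow for
$\Gc(T,w,k)$, and its transition monoid is a submonoid of $M(Q)$.
\end{proof}

\subsection{Self-reference}
\begin{Thm}\label{halting}
From a Turing machine $U$ one can construct a Horn system $\Hc_U$ that has an
aperiodic flow if $U$ halts on the empty input, and has no $\pv V$-flow
otherwise.
\end{Thm}
\begin{proof}
Let $\langle T,U,1^k\rangle$ be a standard self-delimiting binary encoding of two
machines and an integer in unary. Define a game $\Ec(T,U,k)$ as follows. If $U$
halts within $k$ steps, it is the game with one letter, one position and one
move. Otherwise it is $\wh\Sigma$, where
\[\Sigma=\Sigma\bigl(T,\langle T,U,1^{k+1}\rangle,k+1\bigr).\]
The full list of letters, positions and moves of $\Ec(T,U,k)$ can be computed
from $\langle T,U,1^k\rangle$ in polynomial time. Note that this computation
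does not run $T$.

Let $T_0$ be the following machine. On input $\langle T,U,1^k\rangle\ell x\ell'$,
with $\ell,x,\ell'\in\{0,1\}^k$, it computes $\Ec(T,U,k)$ and numbers its letters
and positions from $0$. It reads $\ell,x,\ell'$ as integers, reduces $\ell$ and
$\ell'$ modulo the number of positions and $x$ modulo the number of letters, and
accepts if the result is a move. There is a fixed polynomial in $|T|+|U|+k$ that
bounds the running time of $T_0$ and the numbers of letters and positions.

Now take $T=T_0$. From $U$ we can compute $k_0\geq 1$ such that this bound is at
most $2^k$ for all $k\geq k_0$. Put $w_k=\langle T_0,U,1^k\rangle$ and
\[\Ec_k=\Ec(T_0,U,k),\qquad \Sigma_k=\Sigma(T_0,w_k,k),\qquad
\Hc_U=(\Sigma_{k_0})^h.\]
Lemma~\ref{inflate} and Proposition~\ref{succinct} give
\begin{equation}\label{chain}
\Ec_k\red\Gc(T_0,w_k,k)\red\Sigma_k\qquad(k\geq k_0).
\end{equation}
By definition, $\Ec_k=\wh{\Sigma_{k+1}}$ unless $U$ halts within $k$ steps.

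Suppose that $U$ halts, and let $k_1\geq k_0$ be least such that it halts within
$k_1$ steps. Then $\Ec_{k_1}$ has a flow on the one-state automaton. By
\eqref{chain}, Lemma~\ref{compression}(1) and downward induction, $\Sigma_k$ has
an aperiodic flow for $k_0\leq k\leq k_1$. Hence so does $\Hc_U$.

Suppose that $U$ does not halt. If $\Hc_U$ had a $\pv V$-flow, then
$\|\Sigma_{k_0}\|$ would be finite by Lemma~\ref{compression}(2). But whenever
$k\geq k_0$ and $\|\Sigma_k\|$ is finite, \eqref{chain} and
Lemma~\ref{compression}(3) give
\[\|\Sigma_{k+1}\|<\|\Ec_k\|\leq\|\Sigma_k\|.\]
We would obtain an infinite decreasing sequence of positive integers.
\end{proof}

\section{The Monoid of a Horn System}

Fix a Horn system $\Hc=(X,V,C)$. Its \emph{atoms} are the symbols $v$ and $v^x$,
for $v\in V$ and $x\in X$, together with $\top$ and $\bot$. In each clause $c$,
replace $v'$ with $v^{x_c}$. After adding $\top$ as a premise, we can write the
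clause as an implication between atoms
\begin{equation}\label{implication}
u_1\wedge\cdots\wedge u_k\Rightarrow u_0\qquad(k\geq 1).
\end{equation}
A flow for $\Hc$ on $Q$ is then the same thing as a truth assignment to the
atoms at each state, such that $\top$ is true, $\bot$ is false, the implications
hold, and $v^x$ is true at $q$ if and only if $v$ is true at $qx$.

\subsection{The generators}
Let $\Gamma$ be the graph, with edges coloured by atoms, that is the disjoint
union of:
\begin{itemize}
\item an isolated vertex $o$;
\item for each atom $u$, an edge of colour $u$ with ends $u^-$ and $u^+$;
\item for each implication \eqref{implication}, a cycle of length $2k+1$ whose
edges are coloured $u_1,u_1,\ldots,u_k,u_k,u_0$.
\end{itemize}
Let $D$ be its vertex set, let $\til D=\{\til b\mid b\in D\}$ be a disjoint copy,
and put $B=D\sqcup\til D$. We write $\star$ for $\bot^+$.

\begin{Def}[Generators]
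The alphabet $\Lambda$ consists of the following letters, acting on $B$ by
partial functions that are undefined except as stated. The \emph{plain} letters
are:
\begin{enumerate}
\item each $x\in X$, which fixes $o$ and sends $(v^x)^\pm$ to $v^\pm$ for all
$v\in V$;
\item $\gamma_b$, for $b\in D$, which fixes $D$ pointwise and sends $\til o$ to
$\til b$;
\item $E_{ab}$, for $a,b\in B$, which sends $a$ to $b$;
\item $\tau$, which sends both $\top^-$ and $\top^+$ to $o$.
\end{enumerate}
The remaining letters form the set $I$ of \emph{involutions}:
\begin{enumerate}
\item[(5)] $\zeta$, which exchanges $b$ and $\til b$ for all $b\in D$;
\item[(6)] $y_e$, for each edge $e$ of a cycle, which exchanges one end of $e$
with $u^-$ and the other with $u^+$, where $u$ is the colour of $e$.
\end{enumerate}
\end{Def}

All letters other than $\tau$ act injectively.

\subsection{Set-partition flows}
Suppose that an alphabet acts on a set $R$ by partial functions, and let $Q$ be
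an automaton over that alphabet. As in~\cite{HRS}, a \emph{set-partition flow}
assigns to each $q\in Q$ a subset $Y_q\subseteq R$ and an equivalence relation
$\sim_q$ on $Y_q$ such that, for each letter $g$ and all
$a,b\in Y_q\cap\dom g$,
\begin{equation}\label{sp}
ag,bg\in Y_{qg}\qquad\text{and}\qquad a\sim_q b\iff ag\sim_{qg}bg.
\end{equation}
By induction, \eqref{sp} then holds for all words $g$.

\begin{Lemma}\label{partitions}
Suppose that $\Hc$ has a flow on $Q$, and let the letters of
$\Lambda\setminus X$ act trivially on $Q$. Then there is a set-partition flow on
$Q$ with $Y_q=B$, in which $\{\star\}$ is a class of every $\sim_q$.
\end{Lemma}
\begin{proof}
Let the classes of $\sim_q$ in $D$ be the connected components of the graph
obtained from $\Gamma$ by deleting the edges whose colour is false at $q$. Let
the classes in $\til D$ be their copies.

No cycle loses exactly one edge. Indeed, a false premise removes two edges, and
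if all premises are true then so is the conclusion. Hence the ends of an edge of
$\Gamma$ are equivalent if and only if its colour is true at $q$. Also, vertices
in different components of $\Gamma$ are never equivalent. This gives \eqref{sp}
for the letters $x$, $y_e$ and $\tau$, and shows that $\{\star\}$ is a class. For
$\gamma_b$, note that neither $\til o$ nor $\til b$ is equivalent to a point of
$D$. The cases of $\zeta$ and $E_{ab}$ are immediate.
\end{proof}

For the converse we add a sign. Put $R=B\times\mathbb Z_2$, with $\Lambda$ acting
on the first coordinate. Let a new letter $\nu$ exchange $(\star,0)$ and
$(\star,1)$ and fix all other points of $R$.

\begin{Lemma}\label{contradiction}
Suppose that $\Hc$ has no $\pv V$-flow. Let $Q$ be an automaton over
$\Lambda\cup\{\nu\}$ such that $M(Q)\in\pv V$ and the letters of $I\cup\{\nu\}$
have aperiodic images in $M(Q)$. If a set-partition flow for $R$ on $Q$ has
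$(o,0)\in Y_q$ for some $q$, then $(\star,0)\sim_{q'}(\star,1)$ for some $q'$.
\end{Lemma}
\begin{proof}
Identify $b\in B$ with $(b,0)$. Choose an even $m>0$ such that $qy^m=qy^{m+1}$
for all $q\in Q$ and $y\in I\cup\{\nu\}$. Order $D$ arbitrarily, and consider the
word
\[\rho=\zeta^m\prod_{b\in D}(\gamma_b\zeta^m),\]
which fixes $D$ pointwise. We claim that $o\in Y_q$ implies
$D\subseteq Y_{q\rho}$. Each factor $\zeta^m$ acts trivially on $R$ and leads to a
state fixed by $\zeta$, whose set is therefore closed under $\zeta$. So after the
first factor the set contains $o$ and $\til o$. A factor $\gamma_b\zeta^m$ then
keeps the points of $D$ already present and adds $\til b$. By closure under
$\zeta$, the new set contains $b$ and, once again, $\til o$. This proves the
claim.

Let $Q'=\{q\in Q\mid D\subseteq Y_q\}$. By the claim, $Q'$ is non-empty and is
invariant under $x\rho$ for each $x\in X$. Letting $x$ act as $x\rho$ makes $Q'$
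an automaton over $X$ with $M(Q')\in\pv V$. Declare an atom $u$ true at $q\in Q'$
if $u^-\sim_q u^+$. Applying \eqref{sp} to $\tau$ shows that $\top$ is true.
Applying it to $x\rho$ shows that $v^x$ is true at $q$ if and only if $v$ is true
at $qx\rho$.

Let $e$ be an edge of a cycle, with ends $a,b$, and put $y=y_e$. The word $y^m$
fixes $ay$ and $by$, the word $y^{m+1}$ sends $a,b$ to $ay,by$, and
$qy^m=qy^{m+1}$. So for $q\in Q'$,
\[a\sim_q b\iff ay\sim_{qy^m}by\iff ay\sim_q by.\]
That is, the ends of $e$ are equivalent if and only if its colour is true at
$q$. Transitivity of $\sim_q$ around the cycles now shows that the implications
\eqref{implication} hold at $q$.

Since $\Hc$ has no $\pv V$-flow, $\bot$ must be true at some $q\in Q'$, that is,
$\bot^-\sim_q(\star,0)$. Applying $\nu^m$ and $\nu^{m+1}$, we find that $\bot^-$
is equivalent to both $(\star,0)$ and $(\star,1)$ at $q'=q\nu^m$.
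\end{proof}

\begin{Lemma}\label{folding}
Suppose that $\Hc$ has no $\pv V$-flow. Let
$\psi\colon(\Lambda\cup\{\nu\})^*\to H\rtimes S$ be a homomorphism, where
$H\in\pv G$ and $S\in\pv V$, such that the letters of $I\cup\{\nu\}$ have
aperiodic images in $S$. Then there is a word $w$ such that $\psi(w)$ is
idempotent and $(\star,0)w=(\star,1)$.
\end{Lemma}
\begin{proof}
The product in $H\rtimes S$ is $(h,s)(h',s')=(h\cdot{}^sh',ss')$. Write
$\psi(g)=(h_g,s_g)$, and regard $S$ as an automaton via $sg=ss_g$. Form the
directed graph on $R\times S$ with an edge $(a,s)\to(ag,sg)$ of \emph{weight}
${}^sh_g$ whenever $g$ is a letter and $ag$ is defined. Choose a strongly
connected component $\Omega$ that can be reached from $((\star,0),1)$ and that no
edge leaves.

The weight of a path is the product of the weights of its edges, where an edge
traversed backwards contributes the inverse. Every undirected path in $\Omega$
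can be replaced with a directed path having the same ends and weight. Indeed, if
$e$ is an edge and $p$ is a directed path from its end to its start, then
$p(ep)^{|H|-1}$ can replace the backward traversal of $e$.

Put $Y_s=\{a\mid(a,s)\in\Omega\}$. Write $a\sim_s b$ if there is an undirected
path of weight $1$ in $\Omega$ from $(a,s)$ to $(b,s)$. This is an equivalence
relation. The edges leaving $(a,s)$ and $(b,s)$ along the same letter have the
same weight, and so \eqref{sp} holds. Any point of $R$ can be sent to $(o,0)$
using the $E_{ab}$ and $\nu$, so $(o,0)$ belongs to some $Y_s$. By
Lemma~\ref{contradiction}, $(\star,0)\sim_s(\star,1)$ for some $s$.

Let $w_0$ be the word read along a directed path from $((\star,0),1)$ to
$((\star,0),s)$. Let $w_1$ be the word read along a directed path of weight $1$
from there to $((\star,1),s)$. Then $\psi(w_0w_1)=\psi(w_0)$. Choose $k\geq 1$
with $\psi(w_0)^k$ idempotent. The word $w=w_0^kw_1$ is as required.
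\end{proof}

\subsection{The monoid}
We now stack $n$ copies of $B$, letting the earlier copies control the
involutions of the later ones.

\begin{Def}[The monoid $M(\Hc)$]
Let $\Lambda_n=\{g_j\mid g\in\Lambda,\ 1\leq j\leq n\}$. The letter $g_j$ is
defined on $(b_1,\ldots,b_n)\in B^n$ if and only if $b_j\in\dom g$. It
\emph{fires} if $g$ is plain or if $b_1=\cdots=b_{j-1}=\star$. Where it is
defined, it replaces $b_j$ with $b_jg$ if it fires, and changes nothing
otherwise. We let $M(\Hc)$ be the monoid of partial functions on $B^n$ generated
by $\Lambda_n$.
\end{Def}

The multiplication table of $M(\Hc)$ can be computed from $\Hc$. Since $\zeta_1$
generates a group of order $2$, we have $c(M(\Hc))\geq 1$.

\section{The Undecidability Theorem}

\subsection{The upper bound}
\begin{Prop}\label{upper}
One has $c(M(\Hc))\leq n$. If $\Hc$ has an aperiodic flow, then $c(M(\Hc))=1$.
\end{Prop}
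\begin{proof}
Complete the action on $B^n$ with a sink $\square$. It is enough to construct an
automaton of the required complexity with a subautomaton that maps
homomorphically onto $B^n\cup\{\square\}$. Extend each $g\in\Lambda$ other than
$\tau$ to a permutation $\wh g$ of $B$, and put $\wh\tau=1$.

Take coordinates $h_j\in\Sym(B)$ and $a_j\in B$, for $1\leq j\leq n$, and a flag.
A state represents $\square$ if the flag is raised, and represents the tuple
$(b_j)=(a_jh_j)$ otherwise. The letter $g_j$ acts as follows:
\begin{itemize}
\item if it fires on $(a_1h_1,\ldots,a_nh_n)$, then $h_j$ is replaced with
$h_j\wh g$;
\item if $g=\tau$, then $a_j$ is set to $oh_j^{-1}$;
\item if $a_jh_j\notin\dom g$, then the flag is raised.
\end{itemize}
The map sending a state to what it represents is a surjective homomorphism of
automata. Order the coordinates as $h_1,a_1,\ldots,h_n,a_n$, followed by the
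flag. This is a cascade in which each $h_j$ is acted on by permutations and all
other coordinates are registers. So $c(M(\Hc))\leq n$.

Now suppose that $\Hc$ has a flow on an aperiodic automaton $Q$. We show that
firing can be decided without looking at the registers $a_j$. Take the
equivalence relations $\sim_q$ of Lemma~\ref{partitions}, and choose maps
$f_q\colon B\to B$ with kernel $\sim_q$. By \eqref{sp}, the assignment
$bf_q\mapsto(bg)f_{qg}$, for $b\in\dom g$, is a well-defined partial injection.
Extend it to $\sigma(q,g)\in\Sym(B)$.

Form a cascade with three layers. The first has states
$(q_1,\ldots,q_n)\in Q^n$, and $g_j$ replaces $q_j$ with $q_jg$. It is aperiodic.
The second has states $(i_j,h_j)_{j\leq n}\in(B\times\Sym(B))^n$. The letter $g_j$
replaces $(i_j,h_j)$ with $(i_j\sigma(q_j,g),h_j\wh g)$ provided that
\begin{equation}\label{fire}
g\ \text{is plain}\quad\text{or}\quad i_k=\star f_{q_k}\ \text{for all}\ k<j.
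\end{equation}
Given the state of the first layer, this is a permutation of the second, because
\eqref{fire} involves only entries that are not changed. The third layer consists
of the registers $a_1,\ldots,a_n$ and the flag, updated as before. The transition
monoid of this cascade is in $\pv A\ast\pv G\ast\pv A$.

Call a state \emph{consistent} if the flag is raised or $i_j=(a_jh_j)f_{q_j}$ for
all $j$. At a consistent state with the flag down, \eqref{fire} holds exactly
when $g_j$ fires, since $\{\star\}$ is a class of every $\sim_q$. If $g_j$ is
defined and fires, consistency is preserved by the choice of $\sigma(q_j,g)$. If
it is defined and does not fire, then $g\in I$, so $q_jg=q_j$ and nothing
changes. If it is undefined, the flag is raised. So the consistent states form a
subautomaton, which maps homomorphically onto $B^n\cup\{\square\}$.
\end{proof}

\subsection{The lower bound}
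For $1\leq j\leq n$, put $B_j=\{\star\}^{j-1}\times B^{n-j+1}$.

\begin{Lemma}\label{induction}
Suppose that $\Hc$ has no $\pv V$-flow. Let $1\leq j\leq k\leq n$, let $y\in I$,
and let $\eta\colon\Lambda_n^*\to N$ be a homomorphism with $N\in\pv C_{j-1}$.
Then there is a word $w$ such that $\eta(w)$ is aperiodic and $pw=py_k$ for all
$p\in B_j\cap\dom y_k$.
\end{Lemma}
\begin{proof}
We use induction on $j$. For $j=1$, take $w=y_k$. Assume the statement for some
$j<n$, and let $k\geq j+1$ and $N\in\pv C_j$.

The monoid $N$ divides a semidirect product $A\rtimes N'$, where $A\in\pv A$ and
$N'$ divides some $H\rtimes S$ with $H\in\pv G$ and
$S\in\pv C_{j-1}\subseteq\pv V$. As $\Lambda_n^*$ is free, we may lift $\eta$ to
$A\rtimes N'$, project to $N'$, and lift again to a homomorphism
$\psi\colon\Lambda_n^*\to H\rtimes S$. If $e\in N'$ is idempotent, then
$(a,e)^m=(a({}^ea)^{m-1},e)$, and so $(a,e)$ is aperiodic. Hence $\eta(w)$ is
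aperiodic whenever $\psi(w)$ is idempotent.

Define a homomorphism $\varphi\colon(\Lambda\cup\{\nu\})^*\to\Lambda_n^*$ as
follows. If $g$ is plain, put $\varphi(g)=g_j$. For the other letters, apply the
inductive hypothesis to the $S$-component of $\psi$. For $g\in I$, let
$\varphi(g)$ be the word it provides for $g_j$, and let $\varphi(\nu)$ be the
word it provides for $y_k$. These words have aperiodic images in $S$. By
Lemma~\ref{folding}, there is a word $w'$ such that $\psi(\varphi(w'))$ is
idempotent and $(\star,0)w'=(\star,1)$. Put $w=\varphi(w')$.

Let $p\in B_{j+1}\cap\dom y_k$. For $(b,i)\in R$, let $p[b,i]$ be the tuple
obtained from $py_k^i$ by replacing the $j$th entry with $b$. It belongs to
$B_j\cap\dom y_k$. We claim that
\[p[a]\varphi(g)=p[ag]\]
whenever $a\in R$, $g\in\Lambda\cup\{\nu\}$ and $ag$ is defined. For
$g\in\Lambda$ this holds because $g_j$ fires throughout $B_j$. For $g=\nu$ it
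holds because $y_k$ exchanges $p[\star,0]$ and $p[\star,1]$, and does not fire on
$p[b,i]$ when $b\neq\star$. It follows that
$pw=p[\star,0]\varphi(w')=p[\star,1]=py_k$.
\end{proof}

\begin{Prop}\label{lower}
If $\Hc$ has no $\pv V$-flow, then $c(M(\Hc))=n$.
\end{Prop}
\begin{proof}
Suppose that $M(\Hc)\in\pv C_{n-1}$. Apply Lemma~\ref{induction} with $j=k=n$,
with $y=\zeta$ and with the natural map $\eta\colon\Lambda_n^*\to M(\Hc)$. We
obtain an aperiodic element of $M(\Hc)$ that exchanges $(\star,\ldots,\star,o)$
and $(\star,\ldots,\star,\til o)$, which is impossible. So $c(M(\Hc))\geq n$, and
equality holds by Proposition~\ref{upper}.
\end{proof}

\subsection{The main theorem}
We can now put the pieces together.

\begin{Thm}[Undecidability Theorem for Complexity]\label{main}
Let $n\geq 2$. There is an algorithm that constructs from a Turing machine $U$ a
finite monoid $M$ such that $c(M)=1$ if $U$ halts on the empty input, and
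$c(M)=n$ otherwise.
\end{Thm}
\begin{proof}
Take $M=M(\Hc_U)$, and apply Theorem~\ref{halting} and Propositions~\ref{upper}
and~\ref{lower}.
\end{proof}

\begin{Cor}\label{membership}
For every $k\geq 1$, membership in $\pv C_k$ is undecidable. It is complete for
the recursively enumerable sets under many-one reductions.
\end{Cor}
\begin{proof}
The class $\pv C_k$ is recursively enumerable by \eqref{complexity}.
Theorem~\ref{main}, with $n=k+1$, reduces the halting problem to it.
\end{proof}

\begin{Cor}\label{nobound}
Let $\mathscr K$ be a recursively enumerable class of finite monoids, all of
complexity at least $2$. Then, for each $n\geq 2$, some monoid of complexity $n$
is not in $\mathscr K$. In particular, each computable lower bound for complexity
is at most $1$ on monoids of arbitrarily large complexity.
\end{Cor}
\begin{proof}
Otherwise Theorem~\ref{main} would allow us to enumerate the machines that do
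not halt. For the last statement, let $\mathscr K$ consist of the monoids on
which the bound is at least $2$.
\end{proof}

The Lower Bound Theorem of~\cite[Section 5]{HRS}, at level $0$, gives a decidable
condition on a group mapping monoid which implies that its complexity is at
least $2$.

\begin{Cor}
There is a group mapping monoid of complexity $2$, whose right letter mapping
image has complexity at most $1$, that does not satisfy this condition.
\end{Cor}
\begin{proof}
Let $\mathscr K$ be the class of monoids with a group mapping quotient that
satisfies the condition for some generating set. By Corollary~\ref{nobound},
there is a monoid of complexity $2$ outside $\mathscr K$. Take one of least order.
Its proper quotients are outside $\mathscr K$, and so have complexity at most $1$.
Every non-aperiodic monoid has a group mapping quotient of the same
complexity~\cite[Chapter 4]{qtheor}, so our monoid is group mapping. Its right
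letter mapping image is a proper quotient.
\end{proof}

Recall that a subset of $M$ is \emph{$\pv W$-pointlike} if, under every
relational morphism from $M$ to a member of $\pv W$, it lies in the preimage of
a single element.

\begin{Cor}
For every $k\geq 0$, it is undecidable whether a two-element subset of a finite
monoid is $\pv G\ast\pv C_k$-pointlike. In particular, this is so for
$\pv G\ast\pv A$.
\end{Cor}
\begin{proof}
For any pseudovariety $\pv W$, a monoid $M$ belongs to the Mal'cev product
$\pv A\malce\pv W$ if and only if no pair $\{s^\omega,s^{\omega+1}\}$ of distinct
elements is $\pv W$-pointlike. Indeed, if such a pair lies in the preimage of $t$,
then it lies in the preimage of the idempotent $t^\omega$, which is then not
aperiodic. Conversely, under a product of relational morphisms separating all
such pairs, the preimage of each idempotent is aperiodic. By the Fundamental
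Lemma of Complexity~\cite[Chapter 4]{qtheor},
$\pv C_{k+1}=\pv A\malce(\pv G\ast\pv C_k)$. Now apply
Corollary~\ref{membership}.
\end{proof}

\section{Example: Counting with One Guess}

We end with a small Horn system that isolates the role of guessing. Take $n=2$,
so that $\pv V=\pv A$, and let $m\geq 1$. The alphabet is
$\{0,1\}^m\cup\{\iota\}$. The variables are $p_0$, $p_1$ and $g_t$, for
$t\in\{0,1\}^m$. The clauses with letter $\iota$ are $p_0'$ and $\neg p_1'$. Those
with letter $t$ are
\[p_i\Rightarrow p'_{1-i},\qquad p'_0\wedge p_1'\Rightarrow g_t,\qquad
g_s\wedge g_t\Rightarrow p_i\qquad(i=0,1;\ s\neq t).\]
Informally, a flow must know the parity of the number of letters read since the
last $\iota$. It may lose track upon reading a letter it has guessed, but until
then it is allowed only one guess at a time.

This system $\Hc$ has an aperiodic flow. Take states $(d,\varepsilon)$ with
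$d\in\{0,1\}^m$ and $\varepsilon\in\{0,1\}$. The letter $t$ replaces $d$ with
$d\triangleright t$, and sets $\varepsilon$ to $1$ if $d=t$. The letter $\iota$
sets both coordinates to zero. Where $\varepsilon=1$, make all variables true.
Elsewhere make only $g_d$ and $p_i$ true, where $i$ is the parity of $d$. By
Lemma~\ref{cube} this is an aperiodic flow, and so $c(M(\Hc))=1$.

Now forbid guessing by adding the clauses $g_t\Rightarrow p_i$, and call the
result $\Hc'$. In an aperiodic flow, $p_0$ and $p_1$ would both be true at
$q\iota t^k$ for large $k$. The new clauses would carry this back, one letter at a
time, to $q\iota$, where $p_1$ is false. So $\Hc'$ has no aperiodic flow, and
$c(M(\Hc'))=2$ by Proposition~\ref{lower}.

\end{document}
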